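\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\Br}{\mathit{Br}}
\newcommand{\KZ}{\mathit{KZ}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Weights in the monodromy of KZ equations]
{Weights in the monodromy of KZ equations and gradings of Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monodromy of the Knizhnik--Zamolodchikov equations of a finite reflection group factors through its Hecke algebra. We prove that for every real or complex reflection group, and all complex parameters, this algebra has a non-negative grading which is semisimple in degree zero and satisfies Poincar\'e duality on each block. If the parameters attached to each hyperplane are distinct, the algebra is generated in degrees zero and one, and the logarithm of the full twist satisfies the hard Lefschetz theorem. We also prove the conjecture of Chlouveraki and Jacon that the defect of a character depends only on its block.
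\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite Coxeter group acting on a complexified Euclidean space $V$, with reflections $s_\alpha$, $\alpha\in A$, and let $m$ be a $G$-invariant function on $A$. The Knizhnik--Zamolodchikov (KZ) equations for a function with values in $\C[G]$ are
\begin{equation}\label{e-KZ}
\partial_\xi\psi=\sum_{\alpha\in A}m_\alpha\frac{(\alpha,\xi)}{(\alpha,x)}(s_\alpha+1)\psi+\pi(\xi,\lambda)\psi,\qquad \xi\in V,
\end{equation}
where $\pi(\xi,\lambda)g=(\xi,g\lambda)g$. At $\lambda=0$ they split into systems with values in the irreducible representations $V_j$ of $G$. Felder and Veselov \cite{FV} analysed this degenerate case for integers $m_\alpha\geq0$ and obtained the Poincar\'e polynomial of the space of $m$-harmonic polynomials. They left open the problem of solving the equations with values in $V_j$.

For the symmetric group this problem is solved by hypergeometric integrals \cite{FV2}. Such integrals are expected to exist for all groups and all $m$, but they are not known for the exceptional groups \cite{EV,EMVZ}. Integral formulas would identify the monodromy with a piece of the cohomology of algebraic varieties, and it would then carry weights. We do not find the integrals. We show that the weights exist nevertheless, and that they impose a strong structure on the Hecke algebra through which the monodromy factors.

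The results hold for any finite complex reflection group $G\subset GL(V)$. Let $V^{\rm reg}$ be the complement of the reflection hyperplanes, $X=V^{\rm reg}/G$, and $\Br=\pi_1(X)$. For each orbit $a$ of hyperplanes, let $e_a$ be the order of the pointwise stabilizer of a hyperplane in $a$, and let $\sigma_a\in\Br$ be a positive loop around the corresponding component of the discriminant. For nonzero complex numbers $u=(u_{a,j})$ the Hecke algebra is \cite{BMR}
\[
\cH=\cH(u)=\C[\Br]\Big/\Bigl(\prod_{j=1}^{e_a}(\sigma_a-u_{a,j})\Bigr)_a .
\]
We call $u$ \emph{separated} if $u_{a,j}\neq u_{a,j'}$ for all $a$ and all $j\ne j'$. For \eqref{e-KZ} the parameters are $e^{2\pi im_\alpha}$ and $-1$, so they are separated when no $m_\alpha$ lies in $\frac12+\Z$. We write $J$ for the radical of $\cH$.

\begin{thm}\label{t-grading}
For every $G$ and every $u$ there is an algebra grading $\cH=\bigoplus_{i\geq0}\cH^i$ with the following properties.
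\begin{enumerate}
\item[(i)] The algebra $\cH^0$ is semisimple, and $J=\bigoplus_{i>0}\cH^i$.
\item[(ii)] Each block $\cB$ has even top degree $2d$, and has a symmetrizing form which puts $\cB^i$ and $\cB^{2d-i}$ in duality. In particular the Poincar\'e polynomial of $\cB$ is palindromic.
\item[(iii)] If $u$ is separated, then $\cH$ is generated by $\cH^0$ and $\cH^1$. Thus $\cH\cong\bigoplus_iJ^i/J^{i+1}$ as an algebra.
\end{enumerate}
\end{thm}

We call $d$ the \emph{defect} of $\cB$. The loop $\theta\mapsto e^{i\theta}x$, $0\le\theta\le2\pi$, defines a central element $z\in\Br$, the \emph{full twist}. Let $N\in\cH$ be the logarithm of its unipotent part.

\begin{thm}\label{t-HL}
Let $u$ be separated, and let $P$ be an indecomposable projective module in a block of defect $d$. The radical and socle series of $P$ coincide and have $2d+1$ layers. Moreover $N\in J^2$, and
\[
N^i:\ J^{d-i}P/J^{d-i+1}P\longrightarrow J^{d+i}P/J^{d+i+1}P
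\]
is an isomorphism for $0\le i\le d$.
\end{thm}

The defect can be read off from the Schur elements. Given integers $n=(n_{a,j})$, let $\cH_h$ be the Hecke algebra over $\C[[h]]$ with parameters $u_{a,j}e^{n_{a,j}h}$.

\begin{thm}\label{t-defect}
Suppose that the $u_{a,j}$ are roots of unity. Then $\cH_h$ is the completion of a graded $\C[h]$-algebra, with $\deg h=2$, which lifts the grading of $\cH$. If $\cH_h[h^{-1}]$ is semisimple, then the Schur element of every irreducible character in a block of defect $d$ vanishes at $h=0$ to order exactly $d$.
\end{thm}

In particular this order is constant on blocks. Geck \cite{Geck} proved the constancy for Weyl groups with equal parameters. Chlouveraki and Jacon \cite{CJ} proved it for the groups $G(l,p,n)$ and for the exceptional cases where the blocks are known, and conjectured it for all cyclotomic Hecke algebras.

For example, let $G$ be a Coxeter group with degrees $d_1,\dots,d_n$, and let $m$ be a constant rational number with denominator $e\geq3$. The Schur element of the index character is the Poincar\'e polynomial $\prod_k(1-t^{d_k})/(1-t)$ of the ordinary harmonic polynomials, evaluated at the Hecke parameter. So the defect of the principal block is the number of degrees divisible by $e$. For $E_8$ and $e=3$ this number is $4$. Every indecomposable projective module in that block therefore has Loewy length $9$, and the full twist has a Jordan block of size $5$ on it.

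For $G(l,1,n)$, which includes types $A$ and $B$, gradings were discovered by Brundan and Kleshchev \cite{BK} and by Rouquier \cite{R1}. They come from explicit presentations as quiver Hecke algebras; see also \cite{HM}, and \cite{Rostam} for $G(l,p,n)$. Positivity for $G(l,1,n)$ is related to the Koszul property of the cyclotomic category $\cO$ \cite{RSVV}. To our knowledge, the theorems above were not previously available for general $G$.

Our proofs use no presentation by homogeneous generators, and use the classification of reflection groups only through the standard facts recalled in Section \ref{s-2}. The use of Frobenius weights to grade an algebra goes back to Deligne \cite{Weil}; see \cite{BGS} for representation theory and \cite{Pridham} for fundamental groups. The use of nearby cycles to produce semisimple layers follows \cite{BB}. The point here is that Frobenius preserves the Hecke relations, and that the system \eqref{e-KZ} with regular $\lambda$ supplies the required nearby cycles as $\lambda\to0$.

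Section \ref{s-2} collects the results we quote. Section \ref{s-3} constructs the Frobenius automorphism and proves Theorems \ref{t-defect} and \ref{t-grading}. Section \ref{s-4} treats the limit $\lambda\to0$ and proves Theorem \ref{t-HL}. Section \ref{s-5} gives applications to the equations with values in $V_j$ and to category $\cO$. Open questions are discussed in Section \ref{s-6}.

\section{Hecke algebras, KZ equations and purity}\label{s-2}

\subsection{Hecke algebras}
The generic Hecke algebra over $\Z[u^{\pm1}]$ is free of rank $|G|$ and has a symmetrizing trace. For Coxeter groups both facts are classical \cite{GP}. For complex reflection groups the last cases were settled in \cite{Ts} and \cite{CCPP}, respectively.

The Schur elements $s_\chi$ are defined by writing the trace as $\sum_\chi\chi/s_\chi$. They are Laurent polynomials in roots of the parameters \cite{Malle}, so for $\cH_h$ they lie in $\C[[h]]$. The generic algebra is semisimple over its field of fractions. Hence $\cH_h[h^{-1}]$ is semisimple for a generic choice of $n$.

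\subsection{The KZ functor}\label{ss-KZ}
For each reflection hyperplane $\Pi$ choose an equation $\alpha_\Pi$, and choose, $G$-equivariantly, an element $a_\Pi$ of the group algebra of its pointwise stabilizer. The rational Cherednik algebra $\mathbb H$ is generated by $\C[V]$, $G$ and the Dunkl operators
\[
D_\xi=\partial_\xi+\sum_\Pi\frac{\alpha_\Pi(\xi)}{\alpha_\Pi(x)}a_\Pi .
\]
An $\mathbb H$-module that is finite over $\C[V]$ restricts to an equivariant connection on $V^{\rm reg}$, that is, to a connection on $X$. Category $\cO$ consists of those such modules on which the $D_\xi$ act locally nilpotently.

We use the following results of \cite{GGOR}. The connections coming from $\cO$ have regular singularities. Their monodromy defines an exact functor $\KZ$ to $\cH(u)$-modules, and every $u$ arises from some choice of the $a_\Pi$. This functor is fully faithful on projective objects. It is represented by a projective object $P_{\KZ}$, and $\KZ(P_{\KZ})\cong\cH$.

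For $\lambda\in V^*$ put $\cW=\mathbb H/\sum_\xi\mathbb H(D_\xi+\langle\lambda,\xi\rangle)$. As a $\C[V]$-module this is $\C[V]\otimes\C[G]$. Its horizontal sections are the solutions of
\begin{equation}\label{e-gen}
\partial_\xi\psi=\Bigl(\sum_\Pi\frac{\alpha_\Pi(\xi)}{\alpha_\Pi(x)}a_\Pi+\pi(\xi,\lambda)\Bigr)\psi,
\qquad \pi(\xi,\lambda)g=\langle g\lambda,\xi\rangle g .
\end{equation}
The system \eqref{e-KZ} is the case $a_\Pi=m_\alpha(s_\alpha+1)$.

\subsection{Purity}
We need three theorems. In the first two, $\ell\nmid q$ and weights refer to the geometric Frobenius.
\begin{enumerate}
\item[(P1)] A geometrically irreducible lisse $\bar\Q_\ell$ Weil sheaf on a smooth geometrically connected variety over $\F_q$ becomes, after a constant twist, an \'etale sheaf which is pure of weight $0$. See \cite[1.3]{Weil}, \cite[VII.7]{Laf} and \cite{Del}.
\item[(P2)] Let $\cF$ be lisse and pure of weight $0$ on a smooth curve $C$ over $\F_q$, with smooth completion $j:C\to\bar C$. Then $H^1(C_{\bar\F_q},\cF)$ has integer weights $\geq1$. Its subspace $H^1(\bar C_{\bar\F_q},j_*\cF)$, formed by the classes trivial on all inertia groups, is pure of weight $1$. See \cite[3.2.3, 3.3.5]{Weil}.
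\item[(P3)] Let $\mathcal M$ be a semisimple holonomic algebraic $D$-module on a smooth complex variety, possibly irregular, and let $t$ be a regular function. Then the graded pieces of the monodromy filtration on the nearby cycles $\psi_t\mathcal M$ are semisimple. This is part of Kashiwara's conjecture, proved by Mochizuki \cite{Moc}.
\end{enumerate}

\section{The Frobenius automorphism and the grading theorem}\label{s-3}

\subsection{Frobenius preserves the Hecke relations}
Choose a prime $\ell$ and an isomorphism $\C\cong\bar\Q_\ell$ under which the $u_{a,j}$ become units in the ring of integers $\mathfrak o$ of a finite extension of $\Q_\ell$. This is possible by Cassels' embedding theorem \cite{Cassels}. We identify the two coefficient fields, and measure absolute values in $\C$.

Put $R=\mathfrak o[[y]]$, with maximal ideal $\mathfrak m$. Write $\cH_R(v)$ for the Hecke algebra over $R$ with parameters $v$, and take $v_{a,j}=u_{a,j}(1+y)^{n_{a,j}}$. The group $\cH_R(v)^\times$ is an extension of the finite group $(\cH_R(v)/\mathfrak m)^\times$ by a pro-$\ell$ group.

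Let $F$ be a number field over which $G$ and all its hyperplanes are defined. Take a generic affine line in $V$ defined over $F$, let $C$ be its intersection with $V^{\rm reg}$, and choose a base point in $C(F)$. By Zariski's theorem $\pi_1(C)$ maps onto $\pi_1(V^{\rm reg})$, which has finite index in $\Br$. The loops around the finite punctures of $C$ map to conjugates of the $\sigma_a^{e_a}$. The loop around infinity maps to $z^{-1}$.

Reduce $X$, $C$ and the base point modulo a prime of $F$ of sufficiently large residue characteristic $p$. Let $\F_q$ be any finite extension of the residue field. By the specialization theorem \cite[XIII]{SGA}, the prime-to-$p$ quotient $\Gamma$ of $\pi_1(X_{\bar\F_q})$ is the prime-to-$p$ completion of $\Br$. This identification is compatible with the one for $C$, and it sends loops around boundary components to generators of inertia groups.

The arithmetic Frobenius acts on $\Gamma$ by an automorphism $\varphi$. It raises tame inertia to the $q$-th power, and each component of the discriminant is defined over $\F_q$. Hence
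\begin{equation}\label{e-inertia}
\varphi(\sigma_a)\ \text{ is conjugate in $\Gamma$ to }\ \sigma_a^{\,q}.
\end{equation}
For large $p$ the group $\cH_R(v)^\times$ has order prime to $p$. The natural map from $\Br$ therefore extends to a continuous homomorphism $\rho:\Gamma\to\cH_R(v)^\times$.

\begin{proposition}\label{p-frob}
There is an isomorphism of $R$-algebras $\cH_R(v^q)\to\cH_R(v)$ which sends $g\in\Br$ to $\rho(\varphi(g))$. In particular $\cH(u^q)\cong\cH(u)$ as $\C$-algebras.
\end{proposition}

\begin{proof}
The polynomial $\prod_j(T^q-v_{a,j}^q)$ is divisible by $\prod_j(T-v_{a,j})$. By \eqref{e-inertia}, the element $\rho(\varphi(\sigma_a))$ thus satisfies the Hecke relation with parameters $v^q$, and the homomorphism exists. Its image is a finitely generated $R$-module, hence closed. Since $\varphi(\Br)$ is dense in $\Gamma$, the image contains $\rho(\Gamma)$ and is the whole algebra. Both algebras are free of rank $|G|$, so the map is bijective. For the last assertion set $y=0$.
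\end{proof}

From now until \ref{ss-all}, the $u_{a,j}$ are roots of unity. Enlarge $\F_q$ so that $u^q=u$. The substitution $1+y\mapsto(1+y)^q$ is an automorphism of $R$ taking $v$ to $v^q$. Combining it with Proposition \ref{p-frob}, we obtain a continuous semilinear automorphism $\Phi$ of $\cH_R(v)$ such that $\Phi\rho=\rho\varphi$.

Now extend scalars to $\C[[h]]$, where $h=\log(1+y)$. Then $\Phi$ becomes a $\C$-linear automorphism of $\cH_h$ with
\[
\Phi(h)=qh .
\]
Its reduction to $\cH$ does not depend on $n$.

\subsection{The weights of the radical}
We begin with a lemma which is valid for all separated $u$.

\begin{lemma}\label{l-twist}
Let $u$ be separated, and let $0\to L'\to M\to L\to0$ be an extension of simple $\cH$-modules. Then $z$ acts semisimply on $M$. Consequently $N\in J^2$.
\end{lemma}

\begin{proof}
The central nilpotent element $N$ kills $L$ and $L'$. Suppose that it does not kill $M$. Then it induces an isomorphism $L\to L'$, so $M$ is free over $\C[N]/(N^2)$, of rank $r=\dim L$.

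Take the determinant of the action of $\Br$ over this ring. Each $\sigma_a$ is semisimple, and its eigenspaces are free summands, so its determinant lies in $\C^\times$. The conjugates of the $\sigma_a$ generate $\Br$, so $\det z\in\C^\times$. But $z$ acts as $c(1+N)$ for some scalar $c\neq 0$, which gives $\det z=c^r(1+rN)$. This is a contradiction.

The action of $J$ on extensions gives the standard isomorphism
\begin{equation}\label{e-J}
J/J^2\cong\bigoplus_{L,L'}\Hom_\C(L,L')\otimes\Ext^1_\cH(L,L')^* .
\end{equation}
An element of $J$ which kills all such extensions therefore lies in $J^2$.
\end{proof}

We say that an eigenvalue of $\Phi$ has \emph{degree} $i$ if its absolute value is $q^{i/2}$. After enlarging $\F_q$ again, we may assume that $\Phi$ fixes the isomorphism class of every simple $\cH$-module.

\begin{proposition}\label{p-weights}
The eigenvalues of $\Phi$ on $\cH/J$ have degree $0$. Those on $J/J^2$ have positive integer degrees, all equal to $1$ if $u$ is separated.
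\end{proposition}

\begin{proof}
For each simple module $L$ choose $f_L\in GL(L)$ such that $f_L\,a=\Phi(a)f_L$ on $L$ for all $a\in\cH$. Letting the generator of $\Z$ act by $f_L$, we make $L$ a representation of $\Gamma\rtimes_\varphi\Z$. It is thus a geometrically irreducible lisse Weil sheaf on $X_{\F_q}$.

By (P1) we can rescale $f_L$ so that this sheaf is pure of weight $0$. The eigenvalues of $f_L$ then have absolute value $1$. Since $\Phi$ acts on $\cH/J=\prod_L\End_\C(L)$ by conjugation by the $f_L$, the first assertion follows.

The sheaf $\cF=\Hom_\C(L,L')$ is pure of weight $0$. An extension of $\cH$-modules gives an extension of lisse sheaves on $C_{\bar\F_q}$, so there is a linear map
\begin{equation}\label{e-Ext}
\Ext^1_\cH(L,L')\longrightarrow H^1(C_{\bar\F_q},\cF).
\end{equation}
It is injective. Indeed, a splitting over a subgroup of finite index in $\Gamma$ can be averaged to a splitting over $\Gamma$, and $\rho(\Gamma)$ spans $\cH$.

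The arithmetic Frobenius acts on the source of \eqref{e-Ext} by transport of structure through $\Phi$, $f_L$ and $f_{L'}$. Since $\Phi\rho=\rho\varphi$, the map is equivariant. By (P2), the eigenvalues on $\Ext^1_\cH(L,L')$ have absolute values $q^{-i/2}$ with integers $i\geq1$. The isomorphism \eqref{e-J} is canonical, hence also equivariant. So the eigenvalues on $J/J^2$ have degrees $i\geq1$.

Now let $u$ be separated. On any extension of $L$ by $L'$ the elements $\sigma_a^{e_a}$ act semisimply, and so does $z$ by Lemma \ref{l-twist}. The extension therefore splits over every inertia group of $C$. Thus the image of \eqref{e-Ext} lies in $H^1(\bar C_{\bar\F_q},j_*\cF)$, and (P2) gives $i=1$.
\end{proof}

Let $\cH^i$ be the sum of the generalized eigenspaces of $\Phi$ for the eigenvalues of degree $i$. Since $\Phi$ is an algebra automorphism, $\cH^i\cH^j\subset\cH^{i+j}$. The space $J^k/J^{k+1}$ is a quotient of $(J/J^2)^{\otimes k}$, so its degrees are integers $\geq k$. They equal $k$ in the separated case. This proves parts (i) and (iii) of Theorem \ref{t-grading} for roots of unity.

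\subsection{Proof of Theorem \ref{t-defect}}
The eigenvalues of $\Phi$ on $h^r\cH_h/h^{r+1}\cH_h$ are those on $\cH$ multiplied by $q^r$. Hence the degree $i$ part $\mathsf H^i$ of $\cH_h/h^r\cH_h$ is independent of $r$ for $2r>i$. The sum $\mathsf H=\bigoplus_i\mathsf H^i$ is a graded algebra, free over $\C[h]$, with reduction $\cH$ and completion $\cH_h$. This is the first assertion.

Suppose that $\cH_h[h^{-1}]$ is semisimple, and let $\cB=b\cH$ be a block. The central idempotent $b$ lies in $\cH^0=\mathsf H^0$. The graded modules $b\mathsf H(1-b)$ and $(1-b)\mathsf Hb$ vanish modulo $h$, so they vanish, and $b$ is central in $\mathsf H$. Put $\mathsf B=b\mathsf H$. The degree zero part of its centre is a semisimple algebra with no nontrivial idempotents, so it equals $\C b$.

We first find a homogeneous symmetrizing form. The given trace $\tau$ defines a bimodule isomorphism $\beta$ between the completions of $\mathsf B$ and $\Hom_{\C[h]}(\mathsf B,\C[h])$. Let $\gamma$ be its inverse. Decompose both maps into homogeneous components $\beta_i$ and $\gamma_i$. These are bimodule maps, and their degrees are bounded below.

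We have $\sum_i\gamma_{-i}\beta_i=1$, and each term is a degree zero central element, hence a scalar. So some $\beta_i$ is split injective, and it is bijective by comparison of ranks. It defines a symmetrizing form $\tau_0:\mathsf B\to\C[h]$ which is homogeneous, say of degree $-D$. We have $\tau(a)=\tau_0(wa)$ for a central unit $w$ of the completion of $\mathsf B$. Thus the Schur elements of $\tau$ and $\tau_0$ vanish to the same order.

Let $(a_k)$ be a homogeneous basis of $\mathsf B$, and let $(a_k^\vee)$ be the dual basis for $\tau_0$. The element $c=\sum_ka_ka_k^\vee$ is central of degree $D$. In the representation with character $\chi$ it acts by the nonzero scalar $\chi(1)s^0_\chi$, where $s^0_\chi$ is the Schur element of $\tau_0$ \cite[Ch.~7]{GP}.

Now $h^{-D}c^2$ belongs to the degree zero part of $\mathsf B[h^{-1}]$, which is a finite-dimensional $\C$-algebra. Its eigenvalues are therefore constants. So $(s_\chi^0)^2$ is a nonzero constant multiple of $h^D$. Since $s_\chi\in\C[[h]]$, the number $D=2d$ is even, and $s_\chi$ vanishes to order $d$.

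Modulo $h$, the form $\tau_0$ is a symmetrizing form on $\cB$ supported in degree $2d$. It therefore puts $\cB^i$ and $\cB^{2d-i}$ in duality, and $2d$ is the top degree. This finishes the proof. Choosing $n$ generic, we also obtain Theorem \ref{t-grading}(ii) for roots of unity. \qed

\subsection{Proof of Theorem \ref{t-grading}}\label{ss-all}
The general case now follows from the next proposition.

\begin{proposition}
For every $u$ there are roots of unity $u'$ such that $\cH(u')\cong\cH(u)$ as $\C$-algebras. If $u$ is separated, then $u'$ can be chosen separated.
\end{proposition}

\begin{proof}
Let $Z$ be the Zariski closure of the group generated by $u$ in the torus of parameters. Let $Z^0$ be its identity component, and let $k=[Z:Z^0]$. Choose $p\nmid k$ and $q\equiv1\pmod k$. By Proposition \ref{p-frob}, the set
\[
Y=\{u'\in uZ^0:\ \cH(u')\cong\cH(u)\}
\]
contains $u^{q^i}$ for all $i\geq0$. It is constructible, being the inverse image of an orbit in the variety of structure constants.

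We claim that $Y$ is dense in $uZ^0$. The element $u^k$ generates a dense subgroup of the torus $Z^0$, so no nontrivial character of $Z^0$ sends it to a root of unity. If $f$ is a nonzero regular function on $uZ^0$, then $r\mapsto f(u^{1+kr})$ is therefore a nonzero nondegenerate linear recurrence. By the Skolem--Mahler--Lech theorem \cite{Lech} it has finitely many zeros. So $f$ does not vanish on $Y$, which proves the claim.

It follows that $Y$ contains a nonempty open subset of $uZ^0$. Torsion points are dense in $uZ^0$, and being separated is an open condition.
\end{proof}

\section{The limit $\lambda\to0$ and the hard Lefschetz theorem}\label{s-4}

In this section $u$ is arbitrary unless stated otherwise. Fix $\lambda$ with trivial stabilizer in $G$, and let $\cL$ be the algebraic connection on $X$ defined by \eqref{e-gen}. Its pull-back $\cL'$ under the map $X\times\C^\times\to X$, $(x,t)\mapsto tx$, is given by
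\begin{equation}\label{e-t}
\begin{aligned}
\partial_\xi\psi&=\Bigl(\sum_\Pi\frac{\alpha_\Pi(\xi)}{\alpha_\Pi(x)}a_\Pi+t\,\pi(\xi,\lambda)\Bigr)\psi,\\
t\partial_t\psi&=\Bigl(\sum_\Pi a_\Pi+t\,\pi(x,\lambda)\Bigr)\psi .
\end{aligned}
\end{equation}
These are the KZ equations with spectral parameter $t\lambda$. They have a logarithmic pole along $t=0$.

\subsection{The KZ equations with regular spectral parameter}

\begin{lemma}\label{l-irr}
The algebraic connection $\cL$ is irreducible.
\end{lemma}

\begin{proof}
A subconnection is a $G$-equivariant algebraic subbundle $E$ of the trivial bundle $V^{\rm reg}\times\C[G]$. For generic $x$ let $E_\infty(x)$ be the limit of $E_{tx}$ in the Grassmannian as $t\to\infty$. It depends rationally on $x$.

The subspaces $E_{tx}$ are preserved by $\partial_t-\pi(x,\lambda)-t^{-1}\sum a_\Pi$. Near $t=\infty$ they have a basis regular in $1/t$, and its $t$-derivative tends to $0$. Hence $E_\infty(x)$ is stable under $\pi(x,\lambda)$. For generic $x$ this operator is diagonal with distinct eigenvalues, so $E_\infty(x)$ is spanned by a subset of $G$. By rationality the subset is independent of generic $x$. By equivariance it is stable under left multiplication. It is therefore empty or equal to $G$.
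\end{proof}

The next lemma is a special case of the theory of induction functors of Bezrukavnikov and Etingof \cite{BE}. We recall the argument.

\begin{lemma}\label{l-reg}
The monodromy representation of $\cL$ is the regular representation of $\cH$.
\end{lemma}

\begin{proof}
Denote completion at $0\in V$ by a hat. Let $P\subset\widehat\cW$ be the sum of the generalized eigenspaces of the Euler element of $\mathbb H$. By \cite[Theorem 2.3]{BE}, we have $P\in\cO$ and $\widehat P=\widehat\cW$, and for $M\in\cO$
\[
\Hom(P,M)=\Hom(\widehat\cW,\widehat M)=\{w\in\widehat M:\ D_\xi w=-\langle\lambda,\xi\rangle w\ \text{ for all }\xi\}.
\]
The right-hand side is dual to the fibre at $-\lambda$ of the graded dual $M^\vee$, regarded as a module over the polynomial ring generated by the $D_\xi$.

The module $M^\vee$ lies in category $\cO$ for the dual reflection representation \cite[\S4.2]{GGOR}, so it is locally free near $-\lambda$. It has the same graded dimension as $M$, hence the same rank. Thus $\Hom(P,-)$ is exact, and $\dim\Hom(P,M)=\dim\KZ(M)$. These two properties give $P\cong P_{\KZ}$, so $\KZ(P)\cong\cH$.

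Finally, the equality $\widehat P=\widehat\cW$ gives a formal isomorphism along $t=0$ between the pull-backs of the two connections under $(x,t)\mapsto tx$. Both have regular singularities along $t=0$. So the isomorphism converges, and the monodromy representations agree.
\end{proof}

Recall that the monodromy filtration of a nilpotent operator $N$ is the unique finite increasing filtration $M_\bullet$ such that $NM_i\subset M_{i-2}$ and $N^i:M_i/M_{i-1}\to M_{-i}/M_{-i-1}$ is bijective for $i\geq0$.

\begin{proposition}\label{p-ss}
The monodromy filtration of $N$ on any finitely generated projective $\cH$-module has semisimple quotients.
\end{proposition}

\begin{proof}
The automorphism $(x,t)\mapsto(tx,t)$ identifies $\cL'$ with the pull-back of $\cL$ under the projection to $X$. So $\cL'$ is irreducible by Lemma \ref{l-irr}. Its minimal extension to $X\times\C$ is a simple holonomic $D$-module, to which (P3) applies.

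Since \eqref{e-t} has a logarithmic pole along $t=0$, the nearby cycles form a connection $\Psi$ on $X$ with the same monodromy representation as $\cL$. By Lemma \ref{l-reg} this representation is $\cH$. The monodromy around $t=0$ acts by $z$.

The lattice in which \eqref{e-t} is written shows that $\Psi$ is an iterated extension of direct summands of the system \eqref{e-gen} with $\lambda=0$. Hence $\Psi$ has regular singularities. By (P3) the graded pieces of its monodromy filtration are semisimple connections. As they are regular, their monodromy representations are semisimple. This proves the assertion for $\cH$, and hence for direct summands of free modules.
\end{proof}

\subsection{Proof of Theorem \ref{t-HL}}
Let $u$ be separated. Write $P=\cB\varepsilon$, where $\varepsilon\in\cB^0$ is a primitive idempotent. By Theorem \ref{t-grading}(iii), we have $J^iP=\bigoplus_{k\geq i}P^k$.

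By part (ii) of that theorem, every nonzero element of $P^k$ is multiplied nontrivially by $\cB^{2d-k}$. In particular $P^{2d}\neq0$. An element of $P$ is killed by $J^i$ exactly when all its components have degree greater than $2d-i$. Therefore
\begin{equation}\label{e-rigid}
\soc^{2d+1-i}P=J^iP .
\end{equation}
This is the first assertion. For related arguments about graded self-injective algebras, see \cite{MV}.

By Lemma \ref{l-twist} we have $N\in J^2$, so $N^{d+1}P=0$. The monodromy filtration on $P$ thus satisfies $M_d=P$ and $M_{-d-1}=0$. Its quotients are semisimple by Proposition \ref{p-ss}. It follows that
\[
J^iP\subset M_{d-i}\subset\soc^{2d+1-i}P .
\]
By \eqref{e-rigid} these inclusions are equalities. The radical filtration is therefore the monodromy filtration, which proves the theorem. \qed

\section{Applications to solutions of the KZ equations}\label{s-5}

In this section $u$ consists of roots of unity, and $n$ is chosen so that $\cH_h[h^{-1}]$ is semisimple.

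\begin{lemma}\label{l-lift}
Let $S_h$ be an $\cH_h$-module which is free of finite rank over $\C[[h]]$, and put $S=S_h/hS_h$. If every endomorphism of $S$ lifts to $S_h$, then $S$ admits a grading compatible with that of $\cH$.
\end{lemma}

\begin{proof}
The $\C[[h]]$-module $\Ext^1_{\cH_h}(S_h,S_h)$ is finitely generated and torsion. The kernel of $h$ on it is the cokernel of $\End(S_h)\to\End(S)$, which is zero. So this $\Ext^1$ vanishes.

Let $\partial$ be the continuous derivation of $\cH_h$ which acts by $i$ on $\mathsf H^i$. Let $\nabla_0$ act on $S_h$ as $2h\,d/dh$ in some basis. The map $a\mapsto[\nabla_0,a]-\partial a$ is a $\C[[h]]$-linear derivation from $\cH_h$ to $\End_{\C[[h]]}(S_h)$. It is inner, by the vanishing just proved. So we can correct $\nabla_0$ by a $\C[[h]]$-linear map to obtain an operator $\nabla$ with $[\nabla,a]=\partial a$.

This operator acts on $S$, and $\cH^i$ shifts its generalized eigenvalues by $i$. The eigenvalues in each class modulo $\Z$ give a direct summand of $S$. Shifting the eigenvalues on each summand yields a $\Z$-grading.
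\end{proof}

\subsection{The equations with values in $V_j$}
Let $G$ be a Coxeter group. Denote by $S_j$ the monodromy representation of the system \eqref{e-KZ} with $\lambda=0$ and values in $V_j$.

\begin{thm}
Suppose that all $m_\alpha$ lie in $\Q\setminus(\frac12+\Z)$. Then $S_j$ is an indecomposable graded $\cH$-module, and its grading is unique up to a shift. If $d$ is the defect of its block, its Loewy length is at most $d+1$.
\end{thm}

\begin{proof}
An endomorphism of $S_j$ is a single-valued $G$-equivariant solution $Y(x)\in\End_\C(V_j)$ of
\[
\partial_\xi Y=\sum_{\alpha\in A}m_\alpha\frac{(\alpha,\xi)}{(\alpha,x)}[s_\alpha,Y].
\]
It is meromorphic, since the singularities are regular. Let $(\alpha,x)^kY_k$ be its leading term along a hyperplane. The equation gives $kY_k=m_\alpha[s_\alpha,Y_k]$, and equivariance gives $s_\alpha Y_ks_\alpha=(-1)^kY_k$.

If $k\ne0$, then $Y_k$ anticommutes with $s_\alpha$. So $k=\pm2m_\alpha$ and $k$ is odd, contrary to the assumption. Hence $Y$ is holomorphic. It is homogeneous of degree $0$, because $\sum m_\alpha s_\alpha$ acts on $V_j$ by a scalar. Thus $Y$ is a constant commuting with $G$, and $\End(S_j)=\C$.

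The monodromy for the multiplicities $m_\alpha+n_\alpha h/2\pi i$, with generic integers $n_\alpha$, gives a lift of $S_j$ to which Lemma \ref{l-lift} applies. The degree operators of two gradings differ by an endomorphism, hence by a scalar.

Finally, $z$ acts on $S_j$ by a scalar, so $NS_j=0$. If $d\geq1$, Theorem \ref{t-HL} gives $J^{d+1}\cB=NJ^{d-1}\cB$. If $d=0$, then $J\cB=0$. In both cases $J^{d+1}S_j=0$.
\end{proof}

\subsection{Category $\cO$}

\begin{proposition}
Let $G$ be any complex reflection group, and suppose that the parameters $u$ are roots of unity. Then category $\cO$ is the module category of a $\Z$-graded algebra, and $\KZ$ lifts to a functor from graded modules to graded $\cH$-modules.
\end{proposition}

\begin{proof}
Let $P$ be an indecomposable projective object of $\cO$. It lifts to a projective object $P_h$ of the category deformed over $\C[[h]]$. Endomorphisms of $P$ lift to $P_h$, and $\KZ(P_h)$ is a $\C[[h]]$-free lift of $\KZ(P)$; see \cite{GGOR} and \cite[\S5]{R2}. Since $\KZ$ is fully faithful on projectives, Lemma \ref{l-lift} gives a grading on $\KZ(P)$.

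Take a projective generator $P'$ having $P_{\KZ}$ as a summand. Grade $\KZ(P')$ so that the summand $\KZ(P_{\KZ})=\cH$ has its own grading. Then $\End(P')=\End_\cH(\KZ(P'))$ is graded, and $\KZ$ is given by multiplication by an idempotent of degree zero.
\end{proof}

\section{Concluding remarks}\label{s-6}

For integer multiplicities we have $\cH=\C[G]$, and our grading is trivial. It is therefore different from the grading by polynomial degree studied in \cite{FV}. It describes the solutions for the non-integer multiplicities at which the Hecke algebra fails to be semisimple.

Part (iii) of Theorem \ref{t-grading} cannot hold for all parameters. For $G=\Z/2$ and $m=\frac12$ one has $\cH=\C[N]/(N^2)$, and our construction places $N$ in degree $2$. We expect the hard Lefschetz theorem to remain true for all parameters when it is stated in terms of the grading. Our proof does not give this, because it uses generation in degree one.

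We have not shown that the grading of category $\cO$ is positive, or that it is Koszul. The obstacle is that simple objects with proper support are killed by $\KZ$. We also do not know in general whether the grading of $S_j$ induces its Jantzen filtration.

Finally, the problem of finding integral solutions of the KZ equations for the exceptional groups remains open. The results above establish weights, Poincar\'e duality and the hard Lefschetz theorem for their monodromy without such formulas, and support the expectation \cite{EV} that the formulas exist.

\end{document}
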